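# The ball multipliers of a free group are uniformly bounded only on $L_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** González-Pérez, Lyu, Parcet, Pérez-García, Wang and Zhao proved that the ball multipliers of a free group are uniformly bounded on the mixed radial-angular spaces $L_p(L_2)$ for $3/2<p<3$. The problem on $L_p$ itself remained open. We solve it: for every $p\ne2$ the norms grow at least like a power of the radius. We then extend their theorem to a classification on the scale $L_p(L_q)$, where uniform boundedness holds exactly when $q=2$ and $3/2<p<3$. We also determine, for every $p$, the order of growth of the completely bounded norms and the completely bounded Bochner–Riesz index.

## 1. Introduction

Let $\mathbb F_r$ be the free group on $2\le r\le\infty$ generators, with word length $|g|$, von Neumann algebra $\mathcal L\mathbb F_r$ and trace $\tau$. Write $L_p=L_p(\mathcal L\mathbb F_r)$. Let $S_N$, $P_N$, $B_R^\delta$ and $W_t$ be the Fourier multipliers with symbols
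$$1_{|g|\le N},\qquad 1_{|g|=N},\qquad (1-|g|^2/R^2)_+^\delta,\qquad e^{it|g|}.$$
They also act entrywise on $\mathcal M_K=M_K\otimes\mathcal L\mathbb F_r$, whose normalized trace is again denoted by $\tau$. The completely bounded norm $\|T\|_{\mathrm{cb},p}$ is the supremum over $K$ of the norms of $T$ on $L_p(\mathcal M_K)$.

The *free ball multiplier problem* asks for which $p$ one has $\sup_N\|S_N\|_{p\to p}<\infty$. It goes back to a question of Junge, Nielsen, Ruan and Xu [JNRX]: do the $\lambda_g$, ordered by length, form a Schauder basis of $L_p$?

### Previous results

- Kuhn [K] and Bożejko–Fendler [BF2] treated radial elements. There the range is $3/2<p<3$; the failure at the endpoints is attributed to Ricard in [GLP].
- Let $E$ be the conditional expectation onto the radial subalgebra $\mathcal R$, for $r<\infty$. The main theorem of [GLP] (Theorem A there) states that, uniformly in $N$,
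$$\|E(|S_Nx|^2)^{1/2}\|_p\le C_p\|E(|x|^2)^{1/2}\|_p,\qquad 3/2<p<3.\tag{1.1}$$
That paper also disproves uniform complete boundedness, for $p\neq2$, for the balls of certain deformations of the word length.
- The Schur multipliers associated with $S_N$ are uniformly completely bounded on the Schatten $p$-classes for $1<p<\infty$ [GPPW], so transference gives no counterexample. A negative answer for all $p\ne2$ is expected in [GPPW]. Both [GPPW] and [GLP] list the problem as open. Arhancet [A] obtained growth rates for the oscillating multipliers $W_{\pi/2}S_N$.
- The $L_\infty$ theory of [HSS, MS] and interpolation give $\|S_N\|_{\mathrm{cb},p}\le CN^{|1-2/p|}$, and uniform bounds for $B_R^\delta$ when $\delta>|1-2/p|$. See also [HWW].

### New results

**Theorem 1.** *There is an absolute constant $c>0$ such that, for all $r\ge2$, $N\ge1$ and $2\le p\le\infty$,*
$$\|S_N:C^*_\lambda(\mathbb F_r)\to L_p\|\ \ge\ c\,N^{\frac23\left(\frac12-\frac1p\right)}.$$
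*Consequently, for $1\le p\le\infty$, the $S_N$ are uniformly bounded on $L_p$ if and only if $p=2$. Moreover, there is one $x\in C^*_\lambda(\mathbb F_r)$ with $\sup_N\|S_Nx\|_p=\infty$ for every $p>2$.*

In particular, the question of [JNRX] has a negative answer for every $p\ne2$.

Next let $r<\infty$ and $1\le p,q\le\infty$, and assume $1/s:=|1/p-1/q|\le1/2$. Following Junge and Parcet [JP], define the $L_p$-radial, $L_q$-angular norm of $x\in\mathcal L\mathbb F_r$ by
$$\|x\|_{p,q}=\begin{cases}\sup\{\|xw\|_q:\ w\in\mathcal R,\ \|w\|_s\le1\},&p\ge q,\\ \inf\{\|y\|_q\|w\|_s:\ x=yw,\ y\in L_q,\ w\in L_s(\mathcal R)\},&p\le q.\end{cases}$$
Hölder's inequality and its converse give $\|x\|_{p,p}=\|x\|_p$ and $\|x\|_{p,2}=\|E(|x|^2)^{1/2}\|_p$. So this scale contains both (1.1) and the ball problem.

**Theorem 2.** *For $r,p,q$ as above, the $S_N$ are uniformly bounded for $\|\cdot\|_{p,q}$ if and only if $q=2$ and $3/2<p<3$.*

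The case $q=2$ is the result of [GLP]. What is new is that no other angular exponent works.

Finally, put $\varepsilon_p=|\frac12-\frac1p|$ and
$$\sigma(p)=\max\{\varepsilon_p,\ 3\varepsilon_p-\tfrac12\},\qquad \sigma_0(p)=\max\{\tfrac23\varepsilon_p,\ 3\varepsilon_p-\tfrac12\}.$$
These two exponents agree when $p\le4/3$ or $p\ge4$.

**Theorem 3.** *Let $2\le r\le\infty$, $1\le p\le\infty$, $N\ge1$ and $\delta>0$.*

1. *$\|S_N\|_{\mathrm{cb},p}\asymp_p\|P_N\|_{\mathrm{cb},p}\asymp_pN^{\sigma(p)}$, and $\|S_N\|_{p\to p}\gtrsim N^{\sigma_0(p)}$.*
2. *$\sup_R\|B_R^\delta\|_{\mathrm{cb},p}$ is finite if $\delta>\sigma(p)$ and infinite if $\delta<\sigma(p)$. If $\delta<\sigma_0(p)$, then even $\sup_R\|B_R^\delta\|_{p\to p}$ is infinite.*

For example, the three-dimensional analogy of [GLP] suggests Bochner–Riesz index $0$ on $L_3$. The completely bounded index is in fact $1/6$, and the ordinary index is at least $1/9$. We do not determine the exact order of the ordinary norms for $4/3<p<4$, $p\neq 2$, nor the endpoint $\delta=\sigma(p)$.

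### The idea

The $L_2$-normalized sum over the sphere of radius $n$ has fourth moment of order $n$ and sixth moment of order $n^3$. We multiply its terms by phases, obtained by summing a slowly varying potential along each word. This preserves the second and fourth moments but lowers the sixth to $n^2$. A fixed part of the $L_2$ mass must then lie at height $\sqrt n$, which every $p>2$ detects. Powers of a circular element have moments of these same orders [KS].

Because the potential varies slowly, adding neighbouring spheres with suitable coefficients cancels the large fourth moment. The projection $P_n$ destroys this cancellation.

## 2. Preliminaries

Implicit constants are absolute unless indicated. We use Hölder's inequality, duality and interpolation for noncommutative $L_p$-spaces [PX]. By duality it suffices to treat $p\ge2$ in Theorems 1 and 3. Lower bounds in these theorems need only be proved for $\mathbb F_2=\langle a,b\rangle$, since $\mathbb F_2\subset\mathbb F_r$ preserves length.

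**Lemma 2.1.** *On $\mathbb F_2$, let $\|\cdot\|$ be $\|\cdot\|_{\mathrm{cb},p}$ or the norm from $C^*_\lambda(\mathbb F_2)$ to $L_p$. For $N\ge1$, both $\|P_N\|$ and $\|P_{N+1}\|$ are at most $8\|S_N\|$. Hence $\|S_{N\pm1}\|\le9\|S_N\|$.*

*Proof.* For $g\ne e$, one of the four letters $s$ has $|sg|=|g|-1$, and three have $|sg|=|g|+1$. Therefore
$$\sum_s\lambda_s^*S_N(\lambda_sx)-4S_Nx=P_{N+1}x-3P_Nx,$$
and this also holds for $x=1$. So $\|P_{N+1}-3P_N\|\le8\|S_N\|$. Since $W_\pi$ is a trace-preserving automorphism, the maps $(1\pm W_\pi)/2$ are contractions. They separate the two terms. ∎

The next lemma records the known radial obstruction.

**Lemma 2.2.** *For $r<\infty$ and $n\ge1$ there is a radial polynomial $x$ with $\|x\|_\infty\le4$ such that $\|P_nx\|_p\gtrsim n^{1-3/p}$ for all $p$, and $\|P_nx\|_3^3\gtrsim\log n$.*

*Proof.* Put $d=2r-1$ and $y_n=d^{-n/2}\sum_{|g|=n}\lambda_g$. The spherical transform [K, GLP] identifies $\mathcal R$ with $L_\infty[0,\pi]$, with a measure comparable to $\sin^2\theta\,d\theta$, and
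$$y_n=(1-d^{-1})\frac{\sin(n+1)\theta}{\sin\theta}+2d^{-1}\cos n\theta .$$
Then $x=y_n-y_{n+2}$ is bounded by $4$, and $P_nx=y_n$. Integrating over $\theta\le1/(n+1)$ gives the first bound. The second follows from $\int_0^\pi|\sin(n+1)\theta|^3(\sin\theta)^{-1}d\theta\gtrsim\log n$. ∎

## 3. A random walk estimate

Consider the graph with vertex set $\mathbb Z_K=\mathbb Z/K\mathbb Z$ and two edges, labelled $a$ and $b$, from each $h$ to $h+1$. A *path* $\gamma$ is a starting vertex together with a reduced word in $\mathbb F_2$. The letters $a,b$ move one step up and their inverses move one step down. There are $\frac43K3^m$ paths of length $m\ge1$. The reverse of $\gamma$ is written $\bar\gamma$.

Let $V(u)=\operatorname{dist}(u/K,\mathbb Z)$. Give both edges between $h$ and $h+1$ the *potential* $V(h+\frac12)$, in either direction of travel. Let $V_t(\gamma)$ be the potential of the $t$-th edge of $\gamma$. Then
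$$0\le V_t(\gamma)\le\tfrac12,\qquad|V_{t+1}(\gamma)-V_t(\gamma)|\le1/K.\tag{3.1}$$
For a uniformly random path $\gamma$ of length $2k+j$, put
$$\rho(j,k)=\mathbb E\exp\Big(2i\sum_{t=1}^k\big(V_{k+j+t}(\gamma)-V_t(\gamma)\big)\Big).$$

**Lemma 3.1.** *There is $K_0$ such that $\sum_{j,k=0}^n|\rho(j,k)|\lesssim n+K^2$ for all $K\ge K_0$ and $n\ge1$.*

*Proof.* The signs of the steps of a random path form a stationary reversible Markov chain $(\xi_t)$ on $\{\pm1\}$, which keeps its value with probability $2/3$. The position at any fixed time is uniform on $\mathbb Z_K$ and independent of the signs.

Put $H_t=\xi_1+\dots+\xi_t$ and $\mu_t=H_t-\xi_t/2$. Given $\xi_0$, the process $H_t+\xi_t/2$ is a martingale whose increments are bounded by $2$ and have conditional variance $2$. Doob's inequality gives $\mathbb E[\max_{1\le t\le k}|\mu_t|\mid\xi_0]\lesssim\sqrt k$. By the martingale invariance principle [HH, Chapter 4], the process $u\mapsto H_{\lfloor Lu\rfloor}/\sqrt{2L}$ converges in law to Brownian motion as $L\to\infty$.

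For $\eta=\pm1$ and $h\in\mathbb Z_K$, define
$$f_k^\eta(h)=\mathbb E\Big[\exp\Big(2i\sum_{t=1}^kV(h+\mu_t)\Big)\,\Big|\,\xi_0=\eta\Big]=\sum_{\nu\in\mathbb Z_K}\hat f_k^\eta(\nu)e^{2\pi i\nu h/K}.$$
Set $F_k(\nu)=\max_\eta|\hat f_k^\eta(\nu)|$. We first show that, uniformly in $\nu$,
$$\sum_{k\ge0}F_k(\nu)^2\lesssim1.\tag{3.2}$$

*Step 1: the terms $k\le K$.* Fix the signs and let $R=\max_{1\le t\le k}|\mu_t|$. Discard the $O(R+1)$ values $h\in\{0,\dots,K-1\}$ within distance $R$ of $\frac K2\mathbb Z$. The remaining values form at most two intervals. On each of them, $\exp(2i\sum_tV(h+\mu_t))$ is a unimodular constant times $e^{\pm2ikh/K}$. Summing the geometric series and then averaging over the signs gives
$$F_k(\nu)\lesssim\frac{1+\sqrt k}K+\sum_\pm\frac1{1+\operatorname{dist}(\nu\pm k/\pi,\,K\mathbb Z)}.$$
The squares of the right side have bounded sum over $0\le k\le K$.

*Step 2: the terms $k>K$.* Let $L=\lfloor K^{2/3}\rfloor$ and $m=3L+1$. We claim that there is an absolute $c>0$ such that, for large $K$, all $h$ and $\xi_0$, and all functions $|G|\le1$,
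$$\Big|\mathbb E\Big[\exp\Big(2i\sum_{t=1}^mV(h+\mu_t)\Big)G(h+H_m,\xi_m)\,\Big|\,\xi_0\Big]\Big|\le1-c.\tag{3.3}$$

The point $h$ lies in a closed interval $I$ of length $K/2$ on which $V$ is affine. Let $\eta=\pm1$ point from $h$ towards a farthest endpoint of $I$. Split $\xi_1,\dots,\xi_{3L}$ into three blocks of length $L$, with sums $D_0,D_1,D_2$. Let $\Omega$ be the set of sequences $(\xi_1,\dots,\xi_m)$ for which
$$7\sqrt L\le\eta D_0\le8\sqrt L,\qquad\sqrt L\le D_1\le2\sqrt L,\qquad|D_2|\le\tfrac14\sqrt L,$$
and all partial sums within each of the last two blocks have modulus at most $3\sqrt L$. By the invariance principle, $\mathbb P(\Omega)\gtrsim1$ for large $K$.

For $\omega\in\Omega$, let $\omega'$ be obtained by exchanging the last two blocks and keeping $\xi_m$. This is an injection of $\Omega$ into its complement, and it preserves $(H_m,\xi_m)$. Only three transition probabilities can change, so $\mathbb P(\omega')\ge\mathbb P(\omega)/8$.

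During the exchanged blocks both walks stay in $h+\eta[2\sqrt L,13\sqrt L]$, which lies in $I$ for large $K$. So the phases $2\sum_tV(h+\mu_t)$ of $\omega$ and $\omega'$ differ in absolute value by exactly $2L(D_1-D_2)/K$. For large $K$ this number lies in $[1,5]$. The pair $\omega,\omega'$ therefore contributes to the expectation a term of modulus at most
$$\mathbb P(\omega)+\mathbb P(\omega')-\tfrac18\big(2-2\cos\tfrac12\big)\mathbb P(\omega).$$
This proves (3.3). By the Markov property, $F_k(\nu)\le(1-c)^{\lfloor k/m\rfloor}$. Hence $\sum_{k>K}F_k(\nu)^2\lesssim K^{2/3}e^{-c'K^{1/3}}\lesssim1$, and (3.2) follows.

*Step 3: the sum over $j$.* Let $j\ge1$. Call the signs of the middle $j$ steps $\xi_1,\dots,\xi_j$, and let $h$ be the vertex at which they start. Given these data, the first $k$ steps and the last $k$ steps are independent. Reading the first $k$ steps backwards, and then averaging over $h$, gives
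$$\rho(j,k)=\mathbb E\Big[f_k^{\xi_j}(h+H_j)\overline{f_k^{-\xi_1}(h)}\Big]=\sum_\nu\mathbb E\Big[\hat f_k^{\xi_j}(\nu)\overline{\hat f_k^{-\xi_1}(\nu)}\,e^{2\pi i\nu H_j/K}\Big].$$

Condition on $\xi_j$ and on all $\xi_t$ with $t$ odd. The remaining $\lfloor(j-1)/2\rfloor$ signs are then independent, and each takes both values with probability at least $1/5$. Such a sign $\xi$ satisfies $|\mathbb Ee^{i\alpha\xi}|^2\le1-\frac{16}{25}\sin^2\alpha$. Thus
$$|\rho(j,k)|\lesssim\sum_\nu F_k(\nu)^2\exp\big(-cj\sin^2(2\pi\nu/K)\big).$$
Sum over $k$ using (3.2), and then over $1\le j\le n$. The result is at most a constant times
$$\sum_\nu\min\{n,\ \sin^{-2}(2\pi\nu/K)\}\lesssim n+K^2.$$
The terms with $j=0$ contribute at most $n+1$. ∎

## 4. The counterexample with matrix coefficients

In this section and the next, $r=2$.

**Proposition 4.1.** *If $K_0\le K\le\sqrt n$, there are a polynomial $X\in\mathcal M_K$ and an element $Z\in\mathcal M_K$ such that*
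$$\|X\|_2\lesssim1,\quad\|X\|_4^4\lesssim1+\frac n{K^2},\quad\|Z\|_2\lesssim1,\quad\|Z\|_1\lesssim n^{-1/2},\quad\tau(Z^*P_nX)\gtrsim1.$$

*Proof.* For a path $\gamma$ from $h$ to $h'$ with word $g$, put $[\gamma]=e_{hh'}\otimes\lambda_g$. Then $[\gamma]^*=[\bar\gamma]$. These elements multiply by concatenation and reduction, the product being $0$ if the endpoints do not match. The trace of $[\gamma]$ is $1/K$ if $\gamma$ has length $0$, and is $0$ otherwise. In particular $\|\sum c_\gamma[\gamma]\|_2^2=K^{-1}\sum|c_\gamma|^2$.

Fix a smooth $2\pi$-periodic function $\phi(\theta)=\sum_{u\in\mathbb Z}\beta_ue^{iu\theta}$, supported in $[1,2]+2\pi\mathbb Z$, with $\beta_0=1$. Its coefficients decay rapidly. Define
$$Y_m=3^{-m/2}\sum_{|\gamma|=m}\exp\Big(i\sum_{t=1}^mV_t(\gamma)\Big)[\gamma],\qquad X=\sum_{|u|\le n}\beta_uY_{n+u}.$$
Then $P_nX=Y_n$ and $\|X\|_2\lesssim1$.

*Step 1: a product formula.* For $|\gamma|=m$ and $0\le s\le m$, put
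$$\Psi_s(\gamma)=\sum_{t\le s}V_t(\gamma)-\sum_{t>s}V_t(\gamma).$$
If $T=\sum_k\alpha_kY_k$ is a finite sum, the coefficient of $[\gamma]$ in $TT^*$ is
$$3^{-m/2}\sum_{s=0}^m\sum_{l\ge0}\kappa(s,l)\,\alpha_{s+l}\,\overline{\alpha_{m-s+l}}\;e^{i\Psi_s(\gamma)}.\tag{4.1}$$
Here $\kappa(s,0)=1$. For $l\ge1$, the value of $\kappa(s,l)$ is $2/3$ if $0<s<m$, is $1$ if $m>0$ and $s\in\{0,m\}$, and is $4/3$ if $m=0$.

Indeed, $[\gamma_1][\gamma_2]^*=[\gamma]$ exactly when $\gamma=\gamma'\gamma''$, $\gamma_1=\gamma'w$ and $\gamma_2=\overline{\gamma''}w$, with no cancellation in these products. This decomposition is unique. The potentials along $w$ cancel. For $|\gamma'|=s$ there are $\kappa(s,l)3^l$ admissible paths $w$ of length $l$.

*Step 2: the fourth moment of $X$.* Let $|\gamma|=m\le4n$ and $D=\min\{m,|2n-m|\}$. We claim that the coefficient of $[\gamma]$ in $XX^*$ is
$$O\Big(3^{-m/2}\Big(\frac1K+\frac1{1+D}\Big)\Big).\tag{4.2}$$
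In (4.1) substitute $u=s+l-n$ and $v=m-s+l-n$. Then
$$u+v\equiv m\pmod2,\qquad2s=m+u-v,\qquad2l=2n-m+u+v.$$
The terms with $|u|+|v|\ge D$ contribute $O((1+D)^{-1})$ to the double sum, by the decay of $\beta$. If $m=0$ or $m\ge2n$, there are no other terms.

Let $0<m<2n$, so that $D\le n$. Every pair $(u,v)$ of the right parity with $|u|+|v|<D$ occurs in the sum. For these pairs $0<s<m$ and $l\ge1$, so $\kappa=2/3$. Put $s_0=\lceil m/2\rceil$ and $\theta=V_{s_0}(\gamma)$. By (3.1),
$$\Psi_s(\gamma)=\Psi_{s_0}(\gamma)+(m-2s_0)\theta+(u-v)\theta+O\big((1+|u-v|)^2/K\big).$$
We may drop the last term at a total cost $O(1/K)$. We may then remove the restriction $|u|+|v|<D$ at a cost $O((1+D)^{-1})$. What remains is a constant multiple of
$$\sum_{u+v\equiv m\ (2)}\beta_u\overline{\beta_v}e^{i(u-v)\theta}=\tfrac12\big(|\phi(\theta)|^2+(-1)^m|\phi(\theta+\pi)|^2\big).$$
This is $0$ because $0\le\theta\le\frac12$. So (4.2) holds. Summing squares over all paths of length at most $4n$ gives
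$$\|X\|_4^4=\|XX^*\|_2^2\lesssim1+n/K^2.$$

*Step 3: the moments of $A=Y_nY_n^*$.* For $|\gamma|=2s$ write $\Psi(\gamma)=\Psi_s(\gamma)$. By (4.1),
$$A=\sum_{s=0}^n\kappa_s3^{-s}\sum_{|\gamma|=2s}e^{i\Psi(\gamma)}[\gamma],$$
where $\kappa_0=4/3$, $\kappa_n=1$, and $\kappa_s=2/3$ otherwise. Hence
$$\tau(A)=\tfrac43,\qquad\tau(A^2)\ge\tfrac{16}{27}n\ge\tfrac n2.\tag{4.3}$$

The trace $\tau(A^3)$ is a sum over triples of paths with trivial product. Every triangle in a tree is a tripod. So each such triple has a unique expression $(\bar w_1w_2,\bar w_2w_3,\bar w_3w_1)$, where the paths $w_i$ start at a common vertex and the nonempty ones have distinct first letters.

Put $l_i=|w_i|$. For a triple that contributes, the sum of any two $l_i$ is even and at most $2n$. At most $\frac43K3^{l_1+l_2+l_3}$ tripods have given lengths. Their total contribution to $\tau(A^3)$ is therefore a bounded multiple of the average of $e^{i\Phi}$ over them, where
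$$\Phi=\Psi(\bar w_1w_2)+\Psi(\bar w_2w_3)+\Psi(\bar w_3w_1).$$

Since $\Psi(\bar\gamma)=-\Psi(\gamma)$, permuting the legs changes at most the sign of $\Phi$. So assume $l_2=l_3+2k$ and $l_1=l_2+2j$, with $0\le j,k,l_3\le n$. Let $\Theta_i(t)$ be the total potential of the first $t$ edges of $w_i$. Locating the midpoint of each side gives
$$\begin{aligned}\Psi(\bar w_1w_2)&=\Theta_1(l_1)-\Theta_2(l_2)-2\Theta_1(j),\\ \Psi(\bar w_2w_3)&=\Theta_2(l_2)-\Theta_3(l_3)-2\Theta_2(k),\\ \Psi(\bar w_3w_1)&=\Theta_3(l_3)-\Theta_1(l_1)+2\Theta_1(j+k).\end{aligned}$$
Thus $\Phi=2\big(\Theta_1(j+k)-\Theta_1(j)-\Theta_2(k)\big)$.

Traverse the first $k$ edges of $w_2$ backwards and then the first $j+k$ edges of $w_1$. This gives a path of length $2k+j$. It is uniformly distributed, because every such path has the same number of completions to a tripod. So the average of $e^{i\Phi}$ is $\rho(j,k)$. Summing over $l_3,j,k$ and using Lemma 3.1,
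$$\tau(A^3)\lesssim n(n+K^2)\lesssim n^2.\tag{4.4}$$

*Step 4: the element $Z$.* Let $Q=1_{[n/8,\infty)}(A)$ and $Z=QY_n$. By (4.3), $\tau((1-Q)A^2)\le n/6$, so $\tau(QA^2)\ge n/3$. Cauchy–Schwarz and (4.4) give
$$\tau(Z^*Y_n)=\tau(QA)\ge\frac{\tau(QA^2)^2}{\tau(A^3)}\gtrsim1.$$
Finally, $\|Z\|_2^2=\tau(QA)\le4/3$ and $\|Z\|_1=\tau(QA^{1/2})\le(8/n)^{1/2}\tau(A)$. ∎

For $p\ge2$ with conjugate exponent $p'$, Hölder's inequality gives
$$\|Z\|_{p'}\le\|Z\|_1^{1-2/p}\|Z\|_2^{2/p}.\tag{4.5}$$
Take $K=\lfloor\sqrt n\rfloor$. Then $\|X\|_p\lesssim1$ for $p\le4$, and we obtain
$$\|P_n\|_{\mathrm{cb},p}\gtrsim n^{1/2-1/p},\qquad2\le p\le4.\tag{4.6}$$
Here and below, bounded values of $n$ cause no difficulty, because a nonzero projection has norm at least $1$.

## 5. Scalar coefficients: proof of Theorem 1

**Lemma 5.1.** *There is a linear map $J:\mathcal M_K\to\mathcal L\mathbb F_2$, isometric for the $L_2$ norms, such that*
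$$\|JZ\|_1\le K^{1/2}\|Z\|_1,\qquad\|JX\|_4^2\le2\|X\|_2^2+K^{-1/2}\|X\|_4^2,\qquad JS_n=S_{5n+2K+10}\,J$$
*for all $Z$, all polynomials $X$ and all $n\ge0$.*

*Proof.* Let $\iota$ be the embedding $a\mapsto a^5$, $b\mapsto b^5$. It extends to a trace-preserving embedding of $\mathcal L\mathbb F_2$ into itself. Put $\mathsf c=a^2ba^{-2}$ and $\mathsf d=aba^{-1}$.

The kernel of the map $\mathbb F_2\to\mathbb Z_5$, $a\mapsto1$, $b\mapsto0$, has the Schreier basis consisting of $a^5$ and the $a^iba^{-i}$, $0\le i\le4$. Hence $a^5,b^5,\mathsf c,\mathsf d$ freely generate a subgroup. For $1\le i,j\le K$ define
$$u_i=\mathsf c^i\mathsf d^{K+1-i},\qquad v_j=\mathsf d^{K+1-j}\mathsf c^j,\qquad JX=K^{-1/2}\sum_{i,j}\lambda_{u_i}\iota(X_{ij})\lambda_{v_j}.$$
Reading reduced words in these four generators shows the following.

- (a) The element $u_i\iota(g)v_j$ determines $(i,g,j)$.
- (b) For $j\ne k$, the element $u_i\iota(g)v_jv_k^{-1}\iota(g')u_l^{-1}$ determines $(i,g,j,k,g',l)$.
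- (c) Unless $g=e$ and $i=l$, the element $u_i\iota(g)u_l^{-1}$ is nontrivial and determines $(i,g,l)$.

By (a), $J$ is an $L_2$ isometry.

For the $L_1$ bound, write $Z=Z'Z''$ with $\|Z'\|_2\|Z''\|_2=\|Z\|_1$. Then
$$JZ=K^{-1/2}\sum_k\Big(\sum_i\lambda_{u_i}\iota(Z'_{ik})\Big)\Big(\sum_j\iota(Z''_{kj})\lambda_{v_j}\Big).$$
The inner sums are orthogonal by (a). Cauchy–Schwarz gives $\|JZ\|_1\le K^{-1/2}K\|Z'\|_2\|Z''\|_2$.

For the $L_4$ bound, expand
$$JX(JX)^*=K^{-1}\sum_{i,j,k,l}\lambda_{u_i}\iota(X_{ij})\lambda_{v_jv_k^{-1}}\iota(X_{lk})^*\lambda_{u_l}^*.$$
By (b), the part with $j\ne k$ has $L_2$ norm at most $\|X\|_2^2$. The part with $j=k$ is $K^{-1}\sum_{i,l}\lambda_{u_i}\iota((XX^*)_{il})\lambda_{u_l}^*$. By (c), its constant term is $\|X\|_2^2$, and the rest has $L_2$ norm at most $K^{-1/2}\|XX^*\|_2$.

Finally, in the letters $a,b$,
$$u_i\iota(g)v_j=\big(a^2b^ia^{-1}b^{K+1-i}\big)\big(a^{-1}\iota(g)a\big)\big(b^{K+1-j}ab^ja^{-2}\big).$$
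The outer factors each have length $K+4$. The reduced form of the middle factor is empty, or begins and ends with a power of $a$. Its length is within $2$ of $5|g|$. So the total length is within $2$ of $5|g|+2K+8$. It is therefore at most $5n+2K+10$ if and only if $|g|\le n$. ∎

*Proof of Theorem 1.* For large $n$, take $K=\lfloor n^{1/3}\rfloor$ in Proposition 4.1. Put $M_n=5n+2K+10$ and $\Pi_n=S_{M_n}-S_{M_n-5}$, so that $\Pi_nJ=JP_n$. By Lemma 5.1, the elements $x=JX$ and $z=JZ$ satisfy
$$\|x\|_4\lesssim1,\qquad\|z\|_2\lesssim1,\qquad\|z\|_1\lesssim n^{-1/3},\qquad\tau(z^*\Pi_nx)\gtrsim1.$$

Let $x'=xf(|x|)$, where $f(t)=\min\{1,\Lambda/t\}$. Then $x'\in C^*_\lambda(\mathbb F_2)$, $\|x'\|_\infty\le\Lambda$ and $\|x-x'\|_2\le\|x\|_4^2/\Lambda$. The map $\Pi_n$ is a contraction on $L_2$. So $|\tau(z^*\Pi_nx')|\gtrsim1$ if $\Lambda$ is a large absolute constant. After rescaling, we have $x_n\in C^*_\lambda(\mathbb F_2)$, $z_n\in\mathcal L\mathbb F_2$ and an absolute $c_0>0$ with
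$$\|x_n\|_\infty\le1,\qquad\|z_n\|_2\le1,\qquad\|z_n\|_1\lesssim n^{-1/3},\qquad|\tau(z_n^*\Pi_nx_n)|\ge2c_0.\tag{5.1}$$
Choose $N_n\in\{M_n,M_n-5\}$ so that $y_n:=S_{N_n}x_n$ satisfies
$$|\tau(z_n^*y_n)|\ge c_0.\tag{5.2}$$
Applying (4.5) to $z_n$ gives, for $2\le p\le\infty$,
$$\min\{\|\Pi_nx_n\|_p,\ \|y_n\|_p\}\gtrsim n^{\frac23(\frac12-\frac1p)}.\tag{5.3}$$

Since $5\le M_{n+1}-M_n\le7$, every large $N$ is within a bounded distance of some $N_n$, and $N_n\asymp n$. Lemma 2.1 now gives the stated bound for all large $N$. For the other $N$, use $S_N1=1$.

Unboundedness on $L_p$ follows for $p>2$, and by duality for $p<2$. On $L_2$, each $S_N$ is an orthogonal projection. By the Banach–Steinhaus theorem, the set of $x\in C^*_\lambda(\mathbb F_r)$ with $\sup_N\|S_Nx\|_{2+1/k}=\infty$ is a dense $G_\delta$ for each $k\ge1$. Any $x$ in the intersection of these sets proves the last assertion. ∎

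## 6. Mixed norms: proof of Theorem 2

This is the only section that uses (1.1).

**The case $q=2$.** For $3/2<p<3$, the claim is (1.1). On $\mathcal R$ we have $\|\cdot\|_{p,2}=\|\cdot\|_p$. Lemma 2.2 therefore excludes $p\ge3$, and duality in $L_p(\mathcal R)$ excludes $p\le3/2$.

Now let $q\ne2$, and suppose that the $S_N$ are uniformly bounded for $\|\cdot\|_{p,q}$. In this section constants may depend on that bound. Hölder's inequality and the choice $w=1$ give
$$\|x\|_1\le\|x\|_{p,q}\le\|x\|_\infty.$$
Take $x_n,y_n,z_n$ from (5.1) and (5.2), viewed in $\mathcal L\mathbb F_r$. By (1.1) with exponent $5/2$, every projection $f\in\mathcal R$ satisfies
$$\|y_nf\|_2=\tau\big(E(|y_n|^2)f\big)^{1/2}\lesssim\tau(f)^{1/10}.\tag{6.1}$$

**The case $q>2$.** Here $\|y_n\|_{p,q}\lesssim1$ and $\|z_n\|_{q'}\to0$. If $p\ge q$, then $\|y_n\|_q\lesssim1$, contradicting (5.2).

If $p<q$, write $y_n=y'w$ with $\|y'\|_q\lesssim1$ and $\|w\|_s\le1$. Let $f=1_{(\Lambda,\infty)}(|w|)$. Since $s\ge2$, we have $\tau(f)\le\Lambda^{-2}$. Splitting $y_n=y_n(1-f)+y_nf$ and using (6.1) gives
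$$c_0\lesssim\Lambda\|z_n\|_{q'}+\Lambda^{-1/5}.$$
Letting $n\to\infty$ and then $\Lambda\to\infty$ gives a contradiction.

**The case $q<2$.** Put
$$Q_n=1_{(1,\infty)}(|z_n^*|),\qquad f_n=1_{(\Lambda^2,\infty)}\big(E(|z_n|^2)\big),\qquad z_n'=Q_nz_n(1-f_n).$$
Both $\tau(Q_n)$ and $\|(1-Q_n)z_n\|_2^2$ are at most $\|z_n\|_1$, which tends to $0$. Also $\tau(f_n)\le\Lambda^{-2}$. By (5.2) and (6.1), we can fix $\Lambda$ so that $|\tau(z_n'^*y_n)|\ge c_0/2$ for all large $n$. Since $S_{N_n}$ is self-adjoint on $L_2$ and $\|x_n\|_\infty\le1$,
$$\|S_{N_n}z_n'\|_{p,q}\ge\|S_{N_n}z_n'\|_1\ge c_0/2.$$
On the other hand, every $w\in\mathcal R$ satisfies
$$\|z_n'w\|_q\le\tau(Q_n)^{\frac1q-\frac12}\|z_n(1-f_n)w\|_2\le\Lambda\,\tau(Q_n)^{\frac1q-\frac12}\|w\|_2.$$
If $p\ge q$, use $\|w\|_2\le\|w\|_s$. If $p<q$, take $w=1$. In both cases $\|z_n'\|_{p,q}\to0$, a contradiction. ∎

## 7. Upper bounds: proof of Theorem 3

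Multiplier norms can be tested on polynomials, and our constants will not depend on $r$. So we assume $r<\infty$.

Fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[0,1]$. Let $U_N$ be the multiplier with symbol $\chi(|g|/N)$. The upper bounds follow from a local smoothing estimate for $W_t$.

**Proposition 7.1.** *For $2\le p\le\infty$, $0<T\le\pi$, all $K,N\ge1$ and $x\in\mathcal M_K$,*
$$\Big(\frac1{2T}\int_{-T}^T\|W_tU_Nx\|_p^p\,dt\Big)^{1/p}\lesssim(1+NT)^{\sigma(p)}\|x\|_p,$$
*with the usual meaning when $p=\infty$.*

*Proof.* By interpolation it suffices to treat $p=2,4,\infty$, where $\sigma(p)=0,\frac14,1$. The case $p=2$ is Plancherel's identity.

*The case $p=\infty$.* We recall the bound of [PS, HSS]. Fix an end of the Cayley tree, and let $g=g_0,g_1,\dots$ be the ray from $g$ to that end. For $|z|<1$ put $\zeta_g=\sum_kz^k\delta_{g_k}$. Then
$$z^{|g^{-1}h|}=(1-z^2)\sum_v\zeta_g(v)\zeta_h(v),\qquad\|\zeta_g\|_2^2=(1-|z|^2)^{-1}.$$
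At $p=\infty$, completely bounded Fourier norms equal Herz–Schur norms [BF1]. So the multiplier $z^{|g|}$ has completely bounded norm at most $|1-z^2|/(1-|z|^2)$. For $z=e^{-1/N+i\theta}$ this is at most $1+N|\theta|$.

Write $\chi(u)=\int\psi(s)e^{-u+isu}ds$, with $\psi$ a Schwartz function. It follows that
$$\|W_tU_N\|_{\mathrm{cb},\infty}\le\int|\psi(s)|\,(1+N|t|+|s|)\,ds\lesssim1+N|t|.$$

*The case $p=4$.* We use a splitting of products in the spirit of the free Cotlar identity of Mei and Ricard [MR]. Let $x=\sum x_g\otimes\lambda_g$ and $y=\sum y_g\otimes\lambda_g$ be supported on words of length at most $2N$. Write $h\wedge g$ for the longest common prefix of $h$ and $g$. Define
$$D(x,y)_{g,k}=\sum_{h:\,|h\wedge g|\ge k}x_hy_{h^{-1}g}\quad(1\le k\le|g|),\qquad\|D(x,y)\|^2=\sum_{g,k}\|D(x,y)_{g,k}\|_2^2.$$

Let $\mathsf L_u$ be the projection onto words beginning with $u$. If $u$ is the prefix of $g$ of length $k$, then $D(x,y)_{g,k}$ is the $g$-th coefficient of $(\mathsf L_ux)y$. Hence
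$$\|D(x,y)\|^2\le\sum_{u\ne e}\|\mathsf L_ux\|_2^2\|y\|_\infty^2\le2N\|x\|_2^2\|y\|_\infty^2.$$

Let $\mathsf R_v$ be the projection onto words ending with $v$. The longest common suffix of $h^{-1}g$ and $g$ has length $|g|-|h\wedge g|$. So, if $v$ is the suffix of $g$ of length $|g|-k+1$, then $(xy)_g-D(x,y)_{g,k}$ is the $g$-th coefficient of $x(\mathsf R_vy)$. Hence
$$\|D(x,y)\|\le\sqrt{4N}\,\|xy\|_2+\sqrt{2N}\,\|x\|_\infty\|y\|_2\lesssim\sqrt N\,\|x\|_\infty\|y\|_2.$$

The maps $U_N$ are uniformly bounded on $L_2$ and $L_\infty$, and therefore on $L_4$. Bilinear complex interpolation [BL, Theorem 4.4.1] between $L_2\times L_\infty$ and $L_\infty\times L_2$ gives, for all $x,y\in\mathcal M_K$,
$$\|D(U_Nx,U_Ny)\|\lesssim\sqrt N\,\|x\|_4\|y\|_4.\tag{7.1}$$

Now put $y=U_Nx$, and note that $(W_ty)^*=W_{-t}(y^*)$. We use the identities
$$|h|-|h^{-1}g|=2|h\wedge g|-|g|,\qquad e^{2itj}=1+(1-e^{-2it})\sum_{k=1}^je^{2itk}.$$
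They show that the $g$-th coefficient of $W_ty\,(W_ty)^*$ is
$$e^{-it|g|}\Big((yy^*)_g+(1-e^{-2it})\sum_{k=1}^{|g|}e^{2itk}D(y,y^*)_{g,k}\Big).$$
For $|t|\le T$ we have $|1-e^{-2it}|\le2T$. Parseval's identity in $t$ and (7.1) now give
$$\int_{-T}^T\|W_ty\|_4^4\,dt\lesssim T\|y\|_4^4+T^2\|D(y,y^*)\|^2\lesssim T(1+NT)\|x\|_4^4.\qquad∎$$

*Proof of Theorem 3.* The case $p=2$ is trivial, so let $p>2$.

*Upper bounds.* For $R\le1$ we have $B_R^\delta=P_0$. For $R>1$, put $N=\lceil R\rceil$. Then
$$B_R^\delta=\frac1{2\pi}\int_{-\pi}^\pi k(t)\,W_tU_N\,dt,\qquad k(t)=\sum_{m\in\mathbb Z}(1-m^2/R^2)_+^\delta e^{-imt}.$$
The Fourier transform of $(1-u^2)_+^\delta$ is $O_\delta((1+|\xi|)^{-1-\delta})$. By Poisson summation,
$$|k(t)|\lesssim_\delta N(1+N|t|)^{-1-\delta}\qquad(|t|\le\pi).$$
The same representation and estimate hold for $S_N$, with the Dirichlet kernel and $\delta=0$.

Split the integral into the range $|t|\le1/N$ and the ranges $2^{j-1}/N<|t|\le2^j/N$. By Hölder's inequality and Proposition 7.1, the completely bounded norm is at most
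$$C_\delta\sum_{1\le2^j\le2\pi N}2^{j(\sigma(p)-\delta)}.$$
This is $O_p(N^{\sigma(p)})$ for $\delta=0$, and is bounded in $N$ for $\delta>\sigma(p)$. The bound for $P_N=S_N-S_{N-1}$ follows.

*Lower bounds in (1).* Inequality (4.6) for $p\le4$, and Lemma 2.2 for $p\ge4$, give $\|P_N\|_{\mathrm{cb},p}\gtrsim N^{\sigma(p)}$. Lemma 2.1 transfers this to $S_N$. The bound on the ordinary norm follows from Theorem 1 and Lemmas 2.1 and 2.2.

*Lower bounds in (2).* We use the standard subordination to Riesz means. Take $F\in C_c^\infty(-1,1)$ with $F(0)=1$, and an integer $l>\delta+2$. Put
$$\omega(s)=C\int_s^\infty F^{(l)}(v)(v-s)^{l-\delta-2}dv.$$
This function vanishes for $s\ge1$. Integration by parts shows that it is $O(|s|^{-\delta-2})$ as $s\to-\infty$, so it is integrable. For a suitable constant $C$, the beta integral and Taylor's formula give $F(u)=\int\omega(s)(s-u)_+^\delta ds$.

Since $F((|g|^2-N^2)/N)=1_{|g|=N}$, we obtain
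$$P_N=\int_{-N}^1\omega(s)(N+s)^\delta B^\delta_{\sqrt{N(N+s)}}\,ds.$$
Hence $\|P_N\|\lesssim_\delta N^\delta\sup_R\|B_R^\delta\|$, for both the ordinary and the completely bounded norm. If the completely bounded supremum is finite, part (1) forces $\delta\ge\sigma(p)$. If the ordinary supremum is finite, Lemma 2.2 and (5.3) force $\delta\ge\sigma_0(p)$, because $\Pi_n=\sum_{j=0}^4P_{M_n-j}$. ∎
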